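\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Contact Rigidity of Quotient Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that two isolated quotient singularities with contactomorphic links are isomorphic. More generally, two unitary representations of a compact Lie group are isomorphic as soon as their unit spheres are equivariantly contactomorphic; this is the contact analogue of de Rham's theorem on rotations. In complex dimension at least three, much less than a contactomorphism is needed: the link of one isolated quotient singularity embeds as a hypersurface of contact type in the smooth locus of another only if the two are isomorphic. The proof recovers the character of a representation from two eta invariants, one controlled by smooth topology and the other by Hamiltonian dynamics.
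\end{abstract}

\section{Introduction}

The link of an isolated complex singularity carries a canonical contact structure, given by its complex tangencies \cite{Va}. It is a basic problem to determine how much of the singularity this structure remembers. For normal surfaces, it remembers no more than the oriented link does, by a theorem of Caubel, N\'emethi and Popescu-Pampu \cite{CNP}. In higher dimensions it is a much finer invariant. McLean \cite{Mc} showed that it detects smoothness of normal threefolds, and that under mild hypotheses it detects the minimal discrepancy of a log canonical singularity.

The classical test for questions of this kind is the class of quotient singularities $\C^n/\Gamma$, where $\Gamma \subset \mathrm{U}(n)$ is a finite group acting freely on $S^{2n-1}$. The link is then the spherical space form $S^{2n-1}/\Gamma$. By the theorem of Franz and de Rham \cite{dR}, its diffeomorphism type determines $\Gamma$ up to conjugacy in $\mathrm{O}(2n)$, and Atiyah, Bott and Milnor showed that its $h$-cobordism class already does so \cite{AB}, \cite{Mi}. The singularity, on the other hand, corresponds to the conjugacy class of $\Gamma$ in $\mathrm{U}(n)$ \cite{Pr}. For $n \geq 3$, this is not determined by the oriented link. For instance, the quotients of $\C^3$ by $\Z/3$ with weights $(1,1,1)$ and $(1,2,2)$ have the same oriented link, but only the first is Gorenstein. The contact classification problem asks whether the contact structure supplies exactly the missing information.

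If $\Gamma$ has prime order, it does so for a soft reason: the Chern classes and the oriented homotopy type give the elementary symmetric functions of the weights. Such arguments fail for general $\Gamma$ (see Subsection 2.3). Abreu, Macarini and Moreira \cite{AMM} computed the Conley-Zehnder indices of the non-contractible Reeb orbits on lens spaces with vanishing first Chern class, and used them to tell apart certain diffeomorphic examples. The relation between these indices and the \emph{ages} of the elements of $\Gamma$, in the sense of Ito and Reid \cite{IR}, is also central to the work of McLean and Ritter \cite{MR} and of Gironella and Zhou \cite{GZ}. To our knowledge, the classification itself has remained open, even for lens spaces.

In this paper, we solve this problem for all groups and in all dimensions. Neither freeness nor finiteness is needed: if $V$ and $W$ are unitary representations of a compact Lie group, with unit spheres $S(V)$ and $S(W)$, then
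\begin{displaymath}
S(V) \textrm{ and } S(W) \textrm{ are equivariantly contactomorphic} \quad \Longleftrightarrow \quad V \cong W
\end{displaymath}
This is Theorem~\ref{thm:spheres}. For isolated singularities with $n \geq 3$, we prove a stronger, one-sided statement, Theorem~\ref{thm:classification}: if $\Gamma'$ is nontrivial and $S^{2n-1}/\Gamma'$ merely embeds as a hypersurface of contact type in $(\C^n \setminus 0)/\Gamma$, then $\Gamma$ and $\Gamma'$ are conjugate in $\mathrm{U}(n)$. In particular, the symplectic structure of the smooth locus determines the singularity. This does not follow formally from the contact statement, since contact manifolds with symplectomorphic symplectizations need not even be diffeomorphic \cite{Co}.

The proof is organized around the identity
\begin{displaymath}
-\log\det(1 - g) = \sum_{m \geq 1} \frac{\tr(g^m)}{m}
\end{displaymath}
for a unitary map $g$ without fixed vectors. Dirichlet's theorem on the values of $L$-series at $1$ allows one to recover a character from such sums. The real part of the left side belongs to smooth topology; it is seen by Reidemeister torsion and, in a slightly modified form, by the equivariant eta invariant of the signature operator on the sphere. The imaginary part is, up to a constant factor, the eta invariant of the operator $-i\,d/ds$ on a circle with holonomy $g$, and it is equivalent to the age of $g$. We show that it is preserved by embeddings of contact type. For this we adapt the linking argument of Hofer and Zehnder \cite{HZ} to orbits that close up only after applying $g$, and we keep track of the Morse index. The result is an inequality between ages, and the inequalities for $g$ and $g^{-1}$ together force equality. No holomorphic curves are used. The arithmetic step is of the kind found in \cite{AB} and in the terminal lemma of Morrison and Stevens \cite{MS}; the idea of recovering eigenvalues, up to conjugate pairs, from the indices of iterates also appears in the work of Ginzburg and G\"urel \cite{GG} on pseudo-rotations.

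The paper is arranged in the following way. Section 2 contains our conventions, the statements of the main theorems, and an example. In Section 3, we study the domain enclosed by an embedded sphere. The invariance of the age is proved in Section 4, and characters are recovered in Section 5. Section 6 treats quotient singularities and draws some consequences.


\section{Unitary spheres}

All manifolds, maps and actions are smooth. Contact structures are cooriented, and contactomorphisms preserve the coorientation. (A map that reverses it may be composed with complex conjugation.) The letter $\Gamma$ denotes a finite group.

\subsection{Preliminaries}

Let $V$ be a Hermitian vector space of complex dimension $n$, and let $\langle\,,\rangle$ be the real part of its Hermitian product. Set
\begin{displaymath}
r(x) = \tfrac{1}{2}|x|^2 \qquad \lambda = \tfrac{1}{2}\langle ix, dx \rangle \qquad \omega = d\lambda
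\end{displaymath}
The standard contact structure on the unit sphere $S(V)$ is defined by $\lambda$. The Hamiltonian vector field of a function $H$ is $i\nabla H$, so that $r$ generates the flow $x \mapsto e^{is}x$.

If $V$ is a unitary representation of $\Gamma$, we write $\chi_V$ for its character and $V^\gamma$ for the subspace fixed by $\gamma \in \Gamma$. If the eigenvalues of $\gamma$ are $e^{2\pi i\theta_j}$, with $0 \leq \theta_j < 1$, then its age is
\begin{displaymath}
\age_V(\gamma) = \theta_1 + \cdots + \theta_n
\end{displaymath}
We have
\begin{equation} \label{eq:sum}
\age_V(\gamma^{-1}) + \age_V(\gamma) = n - \dim_\C V^\gamma
\end{equation}
and the Fourier series of $1 - 2\theta$ on the interval $(0,1)$ gives
\begin{equation} \label{eq:difference}
\age_V(\gamma^{-1}) - \age_V(\gamma) = \frac{2}{\pi} \sum_{m \geq 1} \frac{\im \chi_V(\gamma^m)}{m}
\end{equation}

Two results from smooth topology will be used. The first is de Rham's theorem \cite{dR}; see also \cite{Ro}.

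\begin{thm} \label{thm:derham} Two orthogonal representations of a finite group whose unit spheres are equivariantly diffeomorphic are isomorphic. \end{thm}

\noindent The second is a special case of the Atiyah-Bott formula for the equivariant signature \cite{AB}.

\begin{thm} \label{thm:ab} Let $Y$ be a closed oriented manifold of dimension $2n$ with $H^n(Y;\R) = 0$. Suppose that an orientation-preserving diffeomorphism of $Y$ of finite order has exactly two fixed points, with rotation angles $2\pi\theta_j$ and $2\pi\theta'_j$ respectively. Then
\begin{displaymath}
\prod_{j=1}^n |\cot \pi\theta_j| = \prod_{j=1}^n |\cot \pi\theta'_j|
\end{displaymath}
\end{thm}

\noindent The two products are the absolute values of the equivariant eta invariants of small spheres about the fixed points (cf. \cite{APS}).

\subsection{Main theorems}

\begin{defn} Let $(M,\xi)$ be a closed contact manifold of dimension $2n-1$. An embedding $\iota$ of $M$ in a symplectic manifold of dimension $2n$, with symplectic form $\omega$, is \emph{of contact type} if $\iota^*\omega = d\alpha$ for some contact form $\alpha$ that defines $\xi$ with its coorientation. \end{defn}

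\noindent A contactomorphism $S(W) \rightarrow S(V)$, followed by the inclusion in $V$, is an embedding of contact type. So is the restriction to $S(W)$ of a symplectic embedding of a neighborhood of $S(W)$ in $V$.

\begin{thm} \label{thm:embedding} Let $V$ and $W$ be unitary representations of $\Gamma$ of the same dimension $n \geq 2$, and suppose that there is an equivariant embedding $S(W) \rightarrow V$ of contact type. Then $\im\chi_V = \im\chi_W$. If, moreover, $\Gamma$ acts freely on $S(W)$ or has no element of order four, then $V \cong W$. \end{thm}

\begin{thm} \label{thm:spheres} Two unitary representations of a compact Lie group whose unit spheres are equivariantly contactomorphic are isomorphic. \end{thm}

\begin{thm} \label{thm:classification} Let $n \geq 3$, and let $\Gamma, \Gamma' \subset \mathrm{U}(n)$ be nontrivial finite groups acting freely on $S^{2n-1}$. The following are equivalent:
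\begin{enumerate}
\item $\Gamma$ and $\Gamma'$ are conjugate in $\mathrm{U}(n)$;
\item the germs $(\C^n/\Gamma,0)$ and $(\C^n/\Gamma',0)$ are biholomorphic;
\item the links $S^{2n-1}/\Gamma$ and $S^{2n-1}/\Gamma'$ are contactomorphic;
\item the smooth loci $(\C^n \setminus 0)/\Gamma$ and $(\C^n \setminus 0)/\Gamma'$ are symplectomorphic;
\item there is an embedding $S^{2n-1}/\Gamma' \rightarrow (\C^n \setminus 0)/\Gamma$ of contact type.
\end{enumerate}
The same holds for $n = 2$, provided that the embedding in (5) is required to be injective on fundamental groups. \end{thm}

\subsection{An example}

The smooth structure and the characteristic classes of the contact distribution do not suffice for these theorems. Let $\Gamma = \Z/15$, let $t$ be a faithful character, and set
\begin{displaymath}
V = t + t + t^2 + t^4 + t^8 \qquad W = t + t^{-1} + t^{-2} + t^{-4} + t^{-8}
\end{displaymath}
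Conjugation of the last four coordinates is an orientation-preserving isometry $S(V)/\Gamma \rightarrow S(W)/\Gamma$. The multiset $\{1,2,4,8\}$ is invariant under negation modulo $3$ and modulo $5$. Hence $V - W$ lies in the ideal of virtual characters supported on the generators of $\Gamma$. This ideal is a module over $\Z[\zeta]$, where $\zeta$ is a primitive fifteenth root of unity. Since each $1 - \zeta^a$ with $a$ prime to $15$ is a unit, $V - W$ is a multiple of the $K$-theoretic Euler class of $V$, and so it vanishes in $K^0(S(V)/\Gamma)$. The isometry therefore matches the stable classes of the two contact distributions as complex vector bundles. However, $V$ has a repeated weight and $W$ does not. By Theorem~\ref{thm:classification}, neither link embeds with contact type in the symplectization of the other.


\section{The enclosed domain}

In this section, $V$ and $W$ are unitary representations of $\Gamma$ of the same dimension $n \geq 1$, and $\iota: S(W) \rightarrow V$ is an equivariant embedding. Its image bounds a unique compact domain $X \subset V$, which is therefore invariant. By Alexander duality, $X$ has the integral homology of a point.

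\subsection{Fixed points}

\begin{lem} \label{lem:fixed} Each $\gamma \in \Gamma$ has a fixed point in $X$, and $\dim V^\gamma = \dim W^\gamma$. If this dimension is positive, then $\re\chi_V(\gamma) = \re\chi_W(\gamma)$. \end{lem}

\begin{proof} The first assertion is the Lefschetz fixed point theorem. If $V^\gamma \neq 0$, then $V^\gamma$ is connected and unbounded and meets $X$, so it meets $\partial X$. Thus, if either of $V^\gamma$ and $W^\gamma$ is nonzero, $\gamma$ fixes a point $w \in S(W)$. The normal line to $\partial X$ at $\iota(w)$ is fixed by $\gamma$, since $X$ is invariant. As real representations of $\langle\gamma\rangle$, both $V$ and $W$ are then isomorphic to $T_wS(W) \oplus \R$. \end{proof}

\subsection{A round shell}

The contact form induced by an embedding of contact type may have complicated dynamics. The next lemma replaces it by the round one.

\begin{lem} \label{lem:shell} Suppose that $n \geq 2$ and that $\iota$ is of contact type. Then there are numbers $0 < a < b$, an equivariant symplectic embedding
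\begin{displaymath}
\Psi: U = \{ w \in W : a \leq r(w) \leq b \} \longrightarrow V
\end{displaymath}
and compact invariant domains $X_a \subset X_b$ in $V$, with boundaries $\Psi(r^{-1}(a))$ and $\Psi(r^{-1}(b))$, such that $\Psi(U)$ is the closure of $X_b \setminus X_a$. Each $\gamma \in \Gamma$ has a fixed point in the interior of $X_a$. \end{lem}

\begin{proof} Write $\iota^*\omega = d\alpha$, where $\alpha = \rho^2\lambda$ for a positive function $\rho$ on $S(W)$. After averaging $\alpha$, we may assume that $\rho$ is invariant. The form $\alpha - \iota^*\lambda$ is closed, hence exact. Extending a primitive to $V$ and averaging, we find an invariant function $u$ on $V$ such that $\lambda' = \lambda + du$ satisfies $\iota^*\lambda' = \alpha$.

Let $\eta$ be the invariant vector field defined by $\omega(\eta,\cdot) = \lambda'$. It is transverse to $\partial X$, because $\lambda' \wedge \omega^{n-1}$ restricts there to a volume form. Its flow $\psi_t$ expands volume and $\partial X$ is connected, so $\eta$ points outward. Thus $\psi_t$ is defined on $X$ for all $t \leq 0$, and $(t,w) \mapsto \psi_t(\iota(w))$ is an embedding of $(-\infty,0] \times S(W)$ in $X$ that pulls $\lambda'$ back to $e^t\alpha$. The map $(t,w) \mapsto e^{t/2}\rho(w)w$ pulls $\lambda$ back to the same form. Therefore
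\begin{displaymath}
\Psi\left( e^{t/2}\rho(w)w \right) = \psi_t(\iota(w)) \qquad t \leq 0
\end{displaymath}
defines an equivariant symplectic embedding in $X$ of a punctured star-shaped domain $P \subset W$.

For small $c > 0$, the set $\Psi(P \cap \{r > c\})$ is a collar of $\partial X$. Its complement $X_c$ in $X$ is a compact invariant domain with boundary $\Psi(r^{-1}(c))$, and has the homology of a point. Choose small numbers $c < a < b$. Each $\gamma$ has a fixed point in $X_c$, which lies in the interior of $X_a$. \end{proof}


\section{The age}

This section is devoted to the symplectic part of the argument.

\begin{prop} \label{prop:age} Let $V$ and $W$ be unitary representations of $\Gamma$ of the same dimension $n \geq 2$. If there is an equivariant embedding $S(W) \rightarrow V$ of contact type, then $\age_V(\gamma) = \age_W(\gamma)$ for every $\gamma \in \Gamma$. \end{prop}

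\subsection{Finite-dimensional reduction}

We first recall the facts we need about periodic orbits in a vector space. They go back to Amann, Conley and Zehnder \cite{AZ}, \cite{CZ}; an account that includes degenerate orbits is \cite[Chapters 4--6]{Lo}.

Let $R: [0,1] \rightarrow \mathrm{Sp}(V)$ be a path with $R(0) = 1$. We denote by $\mu(R) \in \Z$ its Conley-Zehnder index, defined for degenerate paths as the lower limit of the indices of nearby nondegenerate ones. It has the following properties.
\begin{enumerate}
\item[(a)] It is lower semicontinuous, additive under direct sums, and invariant under conjugation by a fixed symplectic isomorphism.
\item[(b)] For $n = 1$, the path $s \mapsto e^{i\theta s}$ has index $2\lceil \theta/2\pi \rceil - 1$. In particular, its index is at least $-1$ if $\theta > -2\pi$.
\item[(c)] If $\ell$ is a loop in $\mathrm{Sp}(V)$ based at $1$, then $\mu(\ell R) = \mu(R) + 2\deg\ell$.
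\end{enumerate}
Here $\deg \ell$ is the winding number of $\delta \circ \ell$, where $\delta(A)$ is the complex determinant of the unitary factor in the polar decomposition of $A$. For unitary maps $A_1$ and $A_2$, we have $\delta(A_1AA_2) = \det(A_1)\,\delta(A)\det(A_2)$.

Now let $K: \R/\Z \times V \rightarrow \R$ be a Hamiltonian whose Hessian in the second variable has norm at most $L$. The action of a loop $x$ is
\begin{displaymath}
\mathcal{A}_K(x) = \int_0^1 \left( \tfrac{1}{2}\langle -i\dot{x}, x \rangle - K(s,x) \right) ds
\end{displaymath}
Let $Z$ be the space of loops $\sum_{|k| \leq N} e^{2\pi iks}z_k$, with $z_k \in V$. We give it the $L^2$ inner product, and we let $\Pi$ be the orthogonal projection onto $Z$.

\begin{thm} \label{thm:reduction} Suppose that $N$ is large enough in terms of $L$. For each $z \in Z$, there is a unique loop $y = y(z)$ orthogonal to $Z$ such that
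\begin{displaymath}
-i\dot{y} = (1 - \Pi)\nabla K(s,z + y)
\end{displaymath}
The function $F_K(z) = \mathcal{A}_K(z + y(z))$ is of class $C^2$, with gradient
\begin{displaymath}
\nabla F_K(z) = -i\dot{z} - \Pi\nabla K(s,z + y(z))
\end{displaymath}
The map $z \mapsto z + y(z)$ is a bijection from the critical points of $F_K$ to the $1$-periodic orbits of $K$. The Morse index of a critical point is $n(2N+1) + \mu(R)$, where $R$ is the linearized flow along the corresponding orbit. \end{thm}

\noindent By the Morse index we mean the number of negative eigenvalues of the Hessian. The action is strictly convex in the modes $k > N$ and strictly concave in the modes $k < -N$, and $F_K(z)$ is the minimum over the former of the maximum over the latter. Consequently, for two Hamiltonians obeying the same bound $L$,
\begin{equation} \label{eq:monotone}
K \geq K' \quad \Longrightarrow \quad F_K \leq F_{K'}
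\end{equation}

We also need a standard linking lemma with an index estimate (cf. \cite{LS}). In finite dimensions, the proof is short.

\begin{lem} \label{lem:linking} Let $F$ be a $C^2$ function on a Euclidean space $Z = Z_- \oplus Z_+$ such that $|\nabla F(z)| \rightarrow \infty$ as $|z| \rightarrow \infty$, and let $e \in Z_+$ be nonzero. Suppose that $F \leq 0$ on $Z_-$, that $F \rightarrow -\infty$ at infinity in $Z_- \oplus \R e$, and that $F > 0$ on some sphere $S_+$ about the origin of $Z_+$. Then $F$ has a critical point with positive critical value and with Morse index at most $\dim Z_- + 1$. \end{lem}

\begin{proof} Set $d = \dim Z_-$, and let $3\varepsilon$ be the minimum of $F$ on $S_+$. Let $D$ be a half-ball in $Z_- \oplus \R_{\geq 0}e$ of radius larger than that of $S_+$, and so large that $F \leq 0$ on $\partial D$. The disc $D$ meets $S_+$ transversely in one point, so $\partial D$ is nonzero in the reduced homology of $Z \setminus S_+$.

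Choose smooth Morse functions $F_j$ such that $F_j - F$ tends to zero uniformly, together with its first two derivatives. They satisfy the Palais-Smale condition, and their critical points lie in a fixed compact set. Let $c_j \in (\varepsilon,2\varepsilon)$ be a regular value of $F_j$. For large $j$,
\begin{displaymath}
\partial D \subset \{F_j \leq c_j\} \subset Z \setminus S_+
\end{displaymath}
Since $Z$ is contractible, $H_{d+1}(Z,\{F_j \leq c_j\}) \neq 0$. By Morse theory, $F_j$ has a critical point of index $d+1$ with value greater than $\varepsilon$. An accumulation point of these is a critical point of $F$ with value at least $\varepsilon$ and index at most $d+1$. \end{proof}

\subsection{A twisted orbit of small index}

Assume the hypotheses of Proposition~\ref{prop:age}, and take $\Psi$, $U$, $X_a$, $X_b$ as in Lemma~\ref{lem:shell}. Fix $\gamma \in \Gamma$, and denote its actions on $V$ and $W$ by $g$ and $h$. From now on, we use only the relation $\Psi \circ h = g \circ \Psi$. After a translation by a vector fixed by $g$, we may therefore assume that the origin lies in the interior of $X_a$. Write
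\begin{displaymath}
g = e^{iB} \qquad h = e^{iB'}
\end{displaymath}
where $B$ and $B'$ are Hermitian, with eigenvalues in $(0,2\pi]$.

Choose $\tau > 2\pi$ such that $e^{i\tau}$ is not an eigenvalue of $g$. Choose $r_0$ such that $r < r_0$ on $X_b$, and a constant $C > \tau r_0$. By smoothing the convex function $\max(C,\tau r)$, we obtain a function $f$ on $[0,\infty)$ which equals $C$ on $[0,r_0]$, equals $\tau r$ for large $r$, and satisfies
\begin{equation} \label{eq:f}
0 \leq f'(r) \leq \tau \qquad f(r) \geq \tau r
\end{equation}
Let $\varphi$ be a nondecreasing function on $[a,b]$ which equals $0$ near $a$ and $C$ near $b$. Define
\begin{displaymath}
H(x) = \left\{ \begin{array}{l l}
0 & x \in X_a\\
\varphi(r(\Psi^{-1}x)) & x \in \Psi(U)\\
f(r(x)) & x \notin X_b \end{array} \right.
\end{displaymath}
This is a smooth $g$-invariant function on $V$. It vanishes near the origin, equals $\tau r$ outside a compact set, and satisfies
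\begin{equation} \label{eq:H}
H \geq 0 \qquad H \geq \tau r - C
\end{equation}
Let $\phi^H_s$ be its Hamiltonian flow.

\begin{lem} \label{lem:orbit} There is a nonconstant trajectory $v$ of $H$ in $\Psi(U)$ such that $v(1) = gv(0)$ and such that the path
\begin{displaymath}
R(s) = e^{-isB}\, d\phi^H_s(v(0))
\end{displaymath}
satisfies $\mu(R) \leq 1 - n$. \end{lem}

\begin{proof} Set
\begin{displaymath}
K(s,x) = H(e^{isB}x) - \tfrac{1}{2}\langle Bx,x \rangle
\end{displaymath}
This Hamiltonian is $1$-periodic because $H$ is $g$-invariant, and its Hessian is bounded. Its flow is $e^{-isB}\phi^H_s$. Thus $x$ is a $1$-periodic orbit of $K$ precisely when $v = e^{isB}x$ is a trajectory of $H$ with $v(1) = gv(0)$. In that case the linearized flow along $x$ is the path $R$ of the statement, and
\begin{equation} \label{eq:action}
\mathcal{A}_K(x) = \int_0^1 \left( \tfrac{1}{2}\langle -i\dot{v},v \rangle - H(v) \right) ds
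\end{equation}

Choose $N$ so large that Theorem~\ref{thm:reduction} applies to $K$, and also to the Hamiltonians obtained by replacing $H$ by $0$ and by $\tau r - C$. For the latter two, $y(z) = 0$. Their reduced functions are thus $Q_0$ and $Q_\tau + C$, where
\begin{displaymath}
Q_t(z) = \tfrac{1}{2} \sum_{|k| \leq N} \langle (2\pi k + B - t)z_k, z_k \rangle
\end{displaymath}
By (\ref{eq:monotone}) and (\ref{eq:H}),
\begin{equation} \label{eq:bounds}
F_K \leq Q_0 \qquad F_K \leq Q_\tau + C
\end{equation}

Let $Z_-$ be spanned by the modes $k < 0$ and $Z_+$ by the modes $k \geq 0$, so that $\dim Z_- = 2nN$. Let $e \in Z_+$ be a nonzero constant loop. We verify the hypotheses of Lemma~\ref{lem:linking}. Since $0 < B \leq 2\pi < \tau$, the form $Q_0$ is nonpositive on $Z_-$ and positive definite on $Z_+$, while $Q_\tau$ is negative definite on $Z_- \oplus \R e$. By (\ref{eq:bounds}), $F_K \leq 0$ on $Z_-$, and $F_K \rightarrow -\infty$ on $Z_- \oplus \R e$. If $z \in Z$ is small, then $e^{isB}z(s)$ lies in $X_a$ for all $s$. Hence $y(z) = 0$ by uniqueness, and $F_K(z) = Q_0(z)$. So $F_K$ is positive on a small sphere in $Z_+$. Finally, $\nabla K(s,x) - (\tau - B)x$ is bounded, and $B$ commutes with $\Pi$, so $\nabla F_K - \nabla Q_\tau$ is bounded. The form $Q_\tau$ is nondegenerate by the choice of $\tau$, and it follows that $|\nabla F_K| \rightarrow \infty$.

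We obtain an orbit of positive action for which
\begin{displaymath}
n(2N+1) + \mu(R) \leq 2nN + 1
\end{displaymath}
that is, $\mu(R) \leq 1 - n$. It remains to locate the trajectory $v$. By (\ref{eq:action}), a constant trajectory has action $-H \leq 0$, so $v$ is nonconstant. Since $H$ is locally constant near $X_a$ and near $\partial X_b$, $v$ lies either in $\Psi(U)$ or outside $X_b$. In the second case, $r$ is constant along $v$, and the action is $rf'(r) - f(r)$, which is nonpositive by (\ref{eq:f}). Thus $v$ lies in $\Psi(U)$. \end{proof}

\subsection{Comparison of indices}

We now compute the index of the same trajectory from the side of $W$.

\begin{proof}[Proof of Proposition~\ref{prop:age}] Identify $V$ and $W$ with $\C^n$ as Hermitian vector spaces. Let $v$ and $R$ be given by Lemma~\ref{lem:orbit}. The flow of $\varphi \circ r$ on $U$ is $\phi_s(w) = e^{is\varphi'(r(w))}w$. Hence
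\begin{displaymath}
v(s) = \Psi(w(s)) \qquad w(s) = e^{its}w_0 \qquad t = \varphi'(r(w_0))
\end{displaymath}
for some $w_0 \in U$. We have $t > 0$, because $v$ is nonconstant, and $hw_0 = e^{it}w_0$, because $\Psi$ is injective and $v(1) = gv(0)$. Set
\begin{displaymath}
A = d\Psi(w_0) \qquad R'(s) = e^{-isB'}d\phi_s(w_0) \qquad \ell(s) = e^{-isB}\,d\Psi(w(s))\,e^{isB'}A^{-1}
\end{displaymath}
The chain rule gives $R = \ell \cdot AR'A^{-1}$. Differentiating $\Psi \circ h = g \circ \Psi$, we get
\begin{equation} \label{eq:equivariance}
d\Psi(hw)\,h = g\,d\Psi(w)
\end{equation}
so that $\ell(1) = \ell(0) = 1$. By properties (a) and (c),
\begin{equation} \label{eq:index}
\mu(R) = \mu(R') + 2\deg\ell
\end{equation}

We claim first that $\mu(R') \geq -n$. We have
\begin{displaymath}
d\phi_s(w_0)\,u = e^{its}\left( u + is\,\varphi''(r(w_0))\,\langle w_0,u \rangle\, w_0 \right)
\end{displaymath}
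and $w_0$ is an eigenvector of $B'$. Thus $R'$ preserves the line $\C w_0$ and its orthogonal complement. On the complement, $R'(s) = e^{is(t - B')}$. The eigenvalues of $t - B'$ exceed $-2\pi$, so this summand has index at least $-(n-1)$, by (b). On the line, $t - B'$ is a multiple of $2\pi$ which exceeds $-2\pi$. So $R'$ is there the product of a loop $e^{2\pi ims}$, with $m \geq 0$, and a path of shears
\begin{displaymath}
s \mapsto \left( \begin{array}{c c} 1 & 0\\ cs & 1 \end{array} \right)
\end{displaymath}
Conjugation by a diagonal symplectic matrix makes $c$ as small as we please. The constant path has index $-1$, so the path of shears has index at least $-1$, by lower semicontinuity. The claim follows from (a) and (c).

Next we compute $\deg\ell$. Since $n \geq 2$, the shell $U$ is simply connected, and we may write $\delta(d\Psi(w)) = e^{i\vartheta(w)}$ for a continuous real function $\vartheta$ on $U$. By (\ref{eq:equivariance}), the function $\vartheta \circ h - \vartheta$ is constant modulo $2\pi$, hence constant. As $h$ has finite order, this constant is zero. In particular, $\vartheta(w(1)) = \vartheta(w(0))$. The loop $\ell$ is freely homotopic to $\ell A$, and
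\begin{displaymath}
\delta(\ell(s)A) = e^{is(\tr B' - \tr B)}\, e^{i\vartheta(w(s))}
\end{displaymath}
Therefore $2\pi\deg\ell = \tr B' - \tr B$. Now $\tr B = 2\pi(\age_V(\gamma) + \dim_\C V^\gamma)$, and likewise for $B'$. The fixed subspaces have equal dimension by Lemma~\ref{lem:fixed}, so
\begin{displaymath}
\deg\ell = \age_W(\gamma) - \age_V(\gamma)
\end{displaymath}

Combining (\ref{eq:index}) with the bounds $\mu(R) \leq 1 - n$ and $\mu(R') \geq -n$, we find that $2\deg\ell \leq 1$. Since $\deg\ell$ is an integer, we conclude that
\begin{displaymath}
\age_W(\gamma) \leq \age_V(\gamma)
\end{displaymath}
The same inequality holds for $\gamma^{-1}$. By (\ref{eq:sum}) and Lemma~\ref{lem:fixed}, the sum of the two inequalities is an equality. Hence each of them is an equality. \end{proof}


\section{Characters}

Throughout this section, $V$ and $W$ are unitary representations of the same dimension $n$, and $\chi = \chi_V - \chi_W$. The real and imaginary parts of $\chi$ are treated by means of the same arithmetic fact.

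\begin{lem} \label{lem:dirichlet} Let $u: \Z \rightarrow \C$ have period $q$ and vanish on the integers not prime to $q$. Suppose that the series $\sum_{m \geq 1} u(km)/m$ converges to zero for every $k$ prime to $q$. Then $u = 0$. \end{lem}

\begin{proof} Expand $u = \sum a_\psi\psi$ in Dirichlet characters modulo $q$. The series $\sum \psi(m)/m$ converges if and only if $\psi$ is not principal, so the coefficient of the principal character is zero. The hypothesis then says that
\begin{displaymath}
\sum_\psi a_\psi L(1,\psi)\,\psi(k) = 0
\end{displaymath}
for all $k$ prime to $q$, the sum being over the nonprincipal characters. Characters are linearly independent, and $L(1,\psi) \neq 0$ by Dirichlet's theorem. So every $a_\psi$ vanishes. \end{proof}

\subsection{The imaginary part}

\begin{prop} \label{prop:imaginary} If $n \geq 2$ and there is a $\Gamma$-equivariant embedding $S(W) \rightarrow V$ of contact type, then $\im\chi = 0$. \end{prop}

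\begin{proof} Suppose not, and let $\gamma$ be an element of least order $q$ with $\im\chi(\gamma) \neq 0$. The function $u(m) = \im\chi(\gamma^m)$ vanishes unless $m$ is prime to $q$. By Proposition~\ref{prop:age} and equation (\ref{eq:difference}), applied to $\gamma^k$, it satisfies the hypothesis of Lemma~\ref{lem:dirichlet}. Hence $u(1) = 0$, a contradiction. \end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}] Elements of finite order are dense in a compact Lie group, so it suffices to show that $\chi$ vanishes on each finite cyclic subgroup. If $n = 1$, this is the invariance of the rotation number under orientation-preserving conjugacy. If $n \geq 2$, then $\re\chi = 0$ by Theorem~\ref{thm:derham}, and $\im\chi = 0$ by Proposition~\ref{prop:imaginary}. \end{proof}

\subsection{The real part}

An embedding does not provide a diffeomorphism of unit spheres, so Theorem~\ref{thm:derham} is not available for Theorem~\ref{thm:embedding}. We use instead the signature argument of Atiyah and Bott \cite{AB}, which needs no symplectic hypothesis.

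\begin{prop} \label{prop:real} Suppose that $n \geq 1$ and that there is a $\Gamma$-equivariant embedding $\iota: S(W) \rightarrow V$. If $\Gamma$ acts freely on $S(W)$ or has no element of order four, then $\re\chi = 0$. \end{prop}

\begin{proof} Assume first that $\Gamma$ acts freely on $S(W)$ or has odd order. Suppose that $\re\chi \neq 0$, and let $\gamma$ be an element of least order $q$ with $\re\chi(\gamma) \neq 0$. By Lemma~\ref{lem:fixed}, $V^\gamma = W^\gamma = 0$. If $-1$ were an eigenvalue of $\gamma$ on $V$ or on $W$, then $q$ would be even, so the action would be free. The same lemma would give $W^{\gamma^2} \neq 0$, whence $\gamma^2 = 1$. Then $\gamma$ would act as $-1$ on both spaces, which is impossible since $\chi(\gamma) \neq 0$. Thus neither $1$ nor $-1$ is an eigenvalue of any generator of $\langle\gamma\rangle$.

Let $Y$ be the closed $\Gamma$-manifold obtained by gluing the unit disc of $W$ to the domain $X$ along $\iota$. It is a homology sphere of dimension $2n$. Each generator $\gamma^k$ of $\langle\gamma\rangle$ has exactly two fixed points on $Y$, with tangent representations $V$ and $W$. We apply Theorem~\ref{thm:ab}, take logarithms, and use the expansion
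\begin{displaymath}
\log|\cot\pi\theta| = 2\sum_{m \geq 1 \textrm{ odd}} \frac{\cos 2\pi m\theta}{m} \qquad \theta \notin \tfrac{1}{2}\Z
\end{displaymath}
The result is
\begin{displaymath}
\sum_{m \geq 1 \textrm{ odd}} \frac{\re\chi(\gamma^{km})}{m} = 0
\end{displaymath}
Let $u(m) = \re\chi(\gamma^m)$ for $m$ odd, and $u(m) = 0$ for $m$ even. Then $u$ satisfies the hypotheses of Lemma~\ref{lem:dirichlet} with period $2q$. Hence $u(1) = 0$, a contradiction.

Now assume that $\Gamma$ has no element of order four. By the first part, $\re\chi$ vanishes on elements of odd order. Any other element has the form $\sigma\gamma$, where $\sigma$ is an involution and $\gamma$ is an element of odd order commuting with it. We have
\begin{displaymath}
\chi_V(\sigma\gamma) = 2\chi_{V^\sigma}(\gamma) - \chi_V(\gamma)
\end{displaymath}
and likewise for $W$. By Lemma~\ref{lem:fixed}, $V^\sigma$ and $W^\sigma$ have the same dimension. If they are nonzero, then $\iota$ restricts to a $\langle\gamma\rangle$-equivariant embedding $S(W^\sigma) \rightarrow V^\sigma$, and the first part shows that $\chi_{V^\sigma}(\gamma)$ and $\chi_{W^\sigma}(\gamma)$ have the same real part. In either case, $\re\chi(\sigma\gamma) = 0$. \end{proof}

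\noindent Propositions~\ref{prop:imaginary} and~\ref{prop:real} together prove Theorem~\ref{thm:embedding}.

\begin{rem} We do not know whether the extra hypothesis in the last sentence of Theorem~\ref{thm:embedding} can be removed. The excluded case, that of non-free actions with elements of order four, is the one in which the nonlinear similarities of Cappell and Shaneson \cite{CS} occur. This question does not affect Theorems~\ref{thm:spheres} and~\ref{thm:classification}. \end{rem}


\section{Quotient singularities}

\subsection{Proof of the classification}

To lift an embedding of a space form to an embedding of the sphere, we need a variant of Hantzsche's linking form obstruction.

\begin{lem} \label{lem:hantzsche} Let $n \geq 3$, and let $\Lambda \subset \mathrm{U}(n)$ be a nontrivial finite group acting freely on $S^{2n-1}$. Then $M = S^{2n-1}/\Lambda$ does not embed in $S^{2n}$. \end{lem}

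\begin{proof} Let $p$ be the least prime dividing $|\Lambda|$. A Sylow $p$-subgroup of $\Lambda$ is cyclic or generalized quaternion. The $p$-primary cohomology of $\Lambda$ has period $2d$, where $d = 1$ in the first case and $d = 2$ in the second \cite{Sw}. In the second case $n$ is even, so $n/d$ is always an integer greater than $1$. Since $H^j(M;\Z) = H^j(\Lambda;\Z)$ for $j \leq 2n-2$, the $p$-primary parts of $H^{2d}(M;\Z)$ and $H^{2n-2d}(M;\Z)$ are nonzero cyclic groups, generated by a class $x$ and by $x^{n/d-1}$ respectively. The linking pairing is nonsingular, so its value on these two classes is nonzero.

Suppose that $M$ separates $S^{2n}$ into compact domains $D_1$ and $D_2$. By the Mayer-Vietoris sequence, $H^{2d}(M;\Z) = H^{2d}(D_1;\Z) \oplus H^{2d}(D_2;\Z)$. A cyclic $p$-group is indecomposable, so $x$ extends to a torsion class on one of the domains, say $D_1$. This class is the Bockstein of some $y \in H^{2d-1}(D_1;\Q/\Z)$. The linking pairing above is then the value of $y\,x^{n/d-1}$ on the boundary of $D_1$, which is zero. This is a contradiction. \end{proof}

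\begin{proof}[Proof of Theorem~\ref{thm:classification}] By Prill's theorem \cite{Pr}, (2) holds if and only if $\Gamma$ and $\Gamma'$ are conjugate in $\mathrm{GL}_n(\C)$, and this is equivalent to (1). Clearly (1) implies (3). The smooth locus is the symplectization of the link, so (3) implies (4). Restriction to the link shows that (4) implies (5), with an embedding that is injective on fundamental groups.

Assume (5). The embedding lifts to a map
\begin{displaymath}
\iota: S^{2n-1} \longrightarrow \C^n \setminus 0
\end{displaymath}
which is equivariant for the induced homomorphism $\kappa: \Gamma' \rightarrow \Gamma$ of fundamental groups. If $g\,\iota(w) = \iota(w')$ for some $g \in \Gamma$, then $w' = \gamma w$ for some $\gamma \in \Gamma'$, and $g = \kappa(\gamma)$ since $\Gamma$ acts freely. Taking $g = 1$, we see that $\iota$ induces an embedding of $S^{2n-1}/\ker\kappa$. Hence $\kappa$ is injective, by Lemma~\ref{lem:hantzsche} if $n \geq 3$ and by hypothesis if $n = 2$. Thus $\iota$ is an embedding of contact type.

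Let $X$ be the domain that it encloses. Since $\Gamma'$ is nontrivial, Lemma~\ref{lem:fixed} shows that $X$ contains the origin. If $g \in \Gamma$ were not in the image of $\kappa$, then $X$ and $gX$ would be compact domains with a common point and with disjoint connected boundaries. One would then lie in the interior of the other, although they have the same volume. So $\kappa$ is an isomorphism.

Finally, apply Theorem~\ref{thm:embedding} to the group $\Gamma'$, with $W$ the given representation and $V$ the representation $\kappa$. It provides a unitary map that conjugates each $\gamma \in \Gamma'$ to $\kappa(\gamma)$, which is (1). \end{proof}

\subsection{Two consequences}

Because condition (5) involves only one hypersurface, the theorem applies to singular points of arbitrary symplectic orbifolds. By the equivariant Darboux theorem, an isolated singular point has a neighborhood isomorphic to a ball in some $\C^n/\Gamma$; we call the conjugacy class of $\Gamma$ in $\mathrm{U}(n)$ its \emph{type}.

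\begin{cor} Let two closed symplectic orbifolds of dimension at least six have only isolated singular points. If their smooth loci are symplectomorphic, then they have the same number of singular points of each type. \end{cor}

\begin{proof} The singular points correspond to the ends of the smooth locus, so a symplectomorphism induces a bijection between them. It carries a sufficiently small link of a singular point into a Darboux neighborhood of the corresponding point. This is an embedding of contact type, and Theorem~\ref{thm:classification} applies. \end{proof}

In complex dimension three, one need not assume that both singularities are quotients. McLean's theorem \cite{Mc} states that a normal isolated threefold singularity whose link is contactomorphic to the standard $S^5$ is a smooth point.

\begin{cor} Let $\Gamma \subset \mathrm{U}(3)$ act freely on $S^5$. A normal isolated singularity whose link is contactomorphic to $S^5/\Gamma$ is isomorphic to $(\C^3/\Gamma,0)$. \end{cor}

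\begin{proof} Let $A$ be such a germ. By the Grauert-Remmert extension theorem, the universal cover of the punctured germ extends to a finite map $\tilde{A} \rightarrow A$ of normal germs, and $A$ is the quotient of $\tilde{A}$ by the deck group. The contact link of a germ may be computed from any finite holomorphic map to an affine space that is an immersion away from the singular point \cite{Va}, \cite{CNP}. So the link of $\tilde{A}$ is the universal cover of the link of $A$, which is the standard $S^5$. By McLean's theorem, $\tilde{A}$ is smooth. Linearizing the action of the deck group, we find that $A \cong (\C^3/\Gamma',0)$ for some $\Gamma' \subset \mathrm{U}(3)$ acting freely on $S^5$. The conclusion is immediate if $\Gamma$ is trivial, and otherwise follows from Theorem~\ref{thm:classification}. \end{proof}


\begin{thebibliography}{AMM}

\bibitem[AMM]{AMM} M. Abreu, L. Macarini and M. Moreira, \emph{On contact invariants of non-simply connected Gorenstein toric contact manifolds}, Math. Res. Lett. 29 (2022).

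\bibitem[AZ]{AZ} H. Amann and E. Zehnder, \emph{Periodic solutions of asymptotically linear Hamiltonian systems}, Manuscripta Math. 32 (1980), 149--189.

\bibitem[AB]{AB} M. F. Atiyah and R. Bott, \emph{A Lefschetz fixed point formula for elliptic complexes. II. Applications}, Ann. of Math. 88 (1968), 451--491.

\bibitem[APS]{APS} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc. 78 (1975), 405--432.

\bibitem[CS]{CS} S. E. Cappell and J. L. Shaneson, \emph{Non-linear similarity}, Ann. of Math. 113 (1981), 315--355.

\bibitem[CNP]{CNP} C. Caubel, A. N\'emethi and P. Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact 3-manifolds}, Topology 45 (2006), 673--689.

\bibitem[CZ]{CZ} C. Conley and E. Zehnder, \emph{Morse-type index theory for flows and periodic solutions for Hamiltonian equations}, Comm. Pure Appl. Math. 37 (1984), 207--253.

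\bibitem[Co]{Co} S. Courte, \emph{Contact manifolds with symplectomorphic symplectizations}, Geom. Topol. 18 (2014), 1--15.

\bibitem[dR]{dR} G. de Rham, \emph{Reidemeister's torsion invariant and rotations of $S^n$}, in Differential Analysis (Bombay Colloquium, 1964), Oxford Univ. Press, 1964, 27--36.

\bibitem[GG]{GG} V. L. Ginzburg and B. Z. G\"urel, \emph{Pseudo-rotations vs. rotations}, arXiv preprint, 2018.

\bibitem[GZ]{GZ} F. Gironella and Z. Zhou, \emph{Exact orbifold fillings of contact manifolds}, arXiv preprint, 2021.

\bibitem[HZ]{HZ} H. Hofer and E. Zehnder, \emph{Periodic solutions on hypersurfaces and a result by C. Viterbo}, Invent. Math. 90 (1987), 1--9.

\bibitem[IR]{IR} Y. Ito and M. Reid, \emph{The McKay correspondence for finite subgroups of $\mathrm{SL}(3,\C)$}, in Higher-Dimensional Complex Varieties (Trento, 1994), de Gruyter, 1996, 221--240.

\bibitem[LS]{LS} A. C. Lazer and S. Solimini, \emph{Nontrivial solutions of operator equations and Morse indices of critical points of min-max type}, Nonlinear Anal. 12 (1988), 761--775.

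\bibitem[Lo]{Lo} Y. Long, \emph{Index Theory for Symplectic Paths with Applications}, Progr. Math. 207, Birkh\"auser, 2002.

\bibitem[Mc]{Mc} M. McLean, \emph{Reeb orbits and the minimal discrepancy of an isolated singularity}, Invent. Math. 204 (2016), 505--594.

\bibitem[MR]{MR} M. McLean and A. F. Ritter, \emph{The McKay correspondence for isolated singularities via Floer theory}, J. Differential Geom. 124 (2023).

\bibitem[Mi]{Mi} J. Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. 72 (1966), 358--426.

\bibitem[MS]{MS} D. R. Morrison and G. Stevens, \emph{Terminal quotient singularities in dimensions three and four}, Proc. Amer. Math. Soc. 90 (1984), 15--20.

\bibitem[Pr]{Pr} D. Prill, \emph{Local classification of quotients of complex manifolds by discontinuous groups}, Duke Math. J. 34 (1967), 375--386.

\bibitem[Ro]{Ro} M. Rothenberg, \emph{Torsion invariants and finite transformation groups}, in Algebraic and Geometric Topology, Proc. Sympos. Pure Math. 32, Part 1, Amer. Math. Soc., 1978, 267--311.

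\bibitem[Sw]{Sw} R. G. Swan, \emph{The $p$-period of a finite group}, Illinois J. Math. 4 (1960), 341--346.

\bibitem[Va]{Va} A. N. Varchenko, \emph{Contact structures and isolated singularities}, Moscow Univ. Math. Bull. 35 (1980), no. 2, 18--22.

\end{thebibliography}

\end{document}
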